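# The club principle is consistent with all Aronszajn trees being special

Claude

*Autonomous unpublished manuscript*

**Abstract.** Juhász asked whether Ostaszewski's principle ♣ implies the existence of a Souslin tree. We show that it does not. If ZFC is consistent, then so is ZFC + ♣ + "every Aronszajn tree is special".

## 1. Introduction

The principle ♣ [15] asserts that there is a sequence $\langle A_\delta:\delta<\omega_1\text{ limit}\rangle$, with $A_\delta$ cofinal in $\delta$, such that every uncountable $X\subseteq\omega_1$ contains some $A_\delta$. Thinning $X$ along a club shows that $X$ then contains $A_\delta$ for stationarily many $\delta$. Jensen's $\diamondsuit$ is equivalent to ♣ + CH and yields a Souslin tree. Juhász asked whether ♣ alone does (see [14]).

Jensen showed that CH is consistent with all Aronszajn trees being special [4], and Shelah showed that ♣ does not imply CH [16]. The known partial answers to Juhász's question are positive.

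- Miyamoto proved that ♣ + $\mathrm{cov}(\mathcal M)>\aleph_1$ yields a Souslin tree (see [3]).
- Brendle [3] proved the same for ♣ + $\mathrm{cof}(\mathcal M)=\aleph_1$.
- Mildenberger and Shelah [13] showed that several models of ♣ outside these two cases, including the Miller model, also contain Souslin trees.

A negative answer was announced in [5], but that argument proved to be incorrect, and the later papers [3, 13] treat the question as open. We give a negative answer in the following strong form.

**Theorem.** *Assume $\diamondsuit$ and $2^{\aleph_1}=\aleph_2$. There is a proper, $\omega^\omega$-bounding, $\aleph_2$-c.c. forcing which forces that ♣ holds and that every Aronszajn tree is special. In particular, ♣ does not imply the existence of a Souslin tree.*

**Outline.** A condition is a measure on colourings of countably many nodes of countably many trees. Given the colourings of the earlier trees, the expected number of occurrences of a colour along a branch must be bounded, and small for most branches. This requirement concerns all branches through a countable part of the tree, whether or not they have upper bounds. Generic conditions over a countable model $N$ can therefore be transported along isomorphisms of $N$, and $\diamondsuit$ can guess the isomorphism type.

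The main task is to find such a condition forcing a ground-model cofinal subset of $N\cap\omega_1$ into a given uncountable set. This is done by a coupling argument (§6), which rests on a mixing lemma (§§4–5).

**Sources of ideas.** The order is in the spirit of the mixed-support forcings of Fuchino–Shelah–Soukup [6] and Brendle [3]. Guessing isomorphism types follows the proofs of ♣ in Axiom A iterations by Baumgartner (see [8]) and Mildenberger [11]. Random names for Aronszajn trees were studied by Laver [9] and Hirschorn [7], and the duality argument of §5 is inspired by Laver's work. Specialization by a bounding forcing appears in [12]. The limit step in §5 is the merging argument of Blackwell and Dubins [2].

Stronger conditions are smaller. We freely use regular conditional probabilities, Kolmogorov's extension theorem and martingale convergence.

## 2. Tame weights

A *standard tree* is a tree order on $\omega_1$, with no uncountable chain, whose $\alpha$-th level is $[\omega\alpha,\omega\alpha+\omega)$ for all $\alpha<\omega_1$. The disjoint union of $\omega$ copies of an Aronszajn tree is isomorphic to a standard tree. So it suffices to specialize standard trees.

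A *weight* is a countably supported function $w:\omega_1\times\omega\to\mathbb R$. Its second argument is called a *colour*. For a standard tree $T$ put
$$w[t,k]=\sum_{s\le_T t}|w(s,k)|,\qquad \|w\|=\sup_{t,k}w[t,k].$$
Let $R(\gamma,n)$ consist of the pairs $(t,k)$ such that $t$ has height at least $\gamma$, and either $k\ge n$ or the projection of $t$ to level $\gamma$ is not among the first $n$ nodes of that level. Call $w$ *tame* if
$$\|w\|<\infty\quad\text{and}\quad \lim_{n\to\infty}\|w1_{R(\gamma,n)}\|=0\ \text{ for every }\gamma<\omega_1 .$$
The tame weights form a Banach space $\mathcal W(T)$. It contains the finitely supported weights and is closed under pointwise domination. If $w$ is supported on levels below $\delta$, then its norm and its tameness are Borel in $(w,T{\restriction}\delta)$.

**Lemma 2.1.** *For every bounded linear functional $\Lambda$ on $\mathcal W(T)$ there is $\gamma<\omega_1$ such that $\Lambda$ vanishes on all tame weights supported on levels $\ge\gamma$.*

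*Proof.* Suppose not, and assume $\|\Lambda\|\le1$. There is $\eta>0$ such that, for uncountably many $\gamma$, some tame $w_\gamma$ supported on levels $\geq\gamma$ has $\|w_\gamma\|\le1$ and $\Lambda(w_\gamma)>\eta$. By tameness we may assume that $w_\gamma$ is supported on the cones above a finite subset $F_\gamma$ of level $\gamma$.

By [1], every uncountable family of pairwise disjoint finite subsets of $T$ has two members such that no node of one is comparable with a node of the other. By $\omega_1\to(\omega_1,\omega)^2$, infinitely many $F_\gamma$ are pairwise incomparable in this sense. A sum of $n$ corresponding weights has norm at most $1$ and $\Lambda$-value greater than $n\eta$. This is impossible for large $n$. ∎

## 3. The forcing

### 3.1. Measures and rules

Let $I=\omega_2\times\omega_1$, and call $\{\xi\}\times\omega_1$ *column $\xi$*. The point $(\xi,t)$ will carry the colour of node $t$ of the $\xi$-th tree.

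A *measure* is a finite Borel measure $\mu$ on $\omega^a$, where $a=\operatorname{dom}\mu\subseteq I$ is countable. We write $\mu(1)$ for its total mass, $\mu|E$ for $1_E\mu$, and $\mu{\restriction}J$ for its marginal on $a\cap J$. For measures and colourings, ${\restriction}\xi$ means restriction to $\xi\times\omega_1$. The order $\le$ on measures is the setwise order. Sets and functions on $\omega^a$ are identified with their pullbacks to larger domains.

A *rule* $K$ from $a$ to $b\supseteq a$ consists of Borel probability kernels $K_\xi$. The kernel $K_\xi$ draws the new values (those on $b\setminus a$) in column $\xi$, and depends only on the old and new values in columns $<\xi$. The measure $\mu K$ is obtained by drawing the old values by $\mu$, and then the new values column by column. We call $\mu K$ a *horizontal extension* of $\mu$. Under $\mu K$, given the columns $<\xi$, the old and new values in column $\xi$ are independent, with the laws prescribed by $\mu$ and $K_\xi$.

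By disintegration, a measure with marginal $\mu$ is a horizontal extension exactly when the following holds for each $\xi$: the new values in columns $\le\xi$ are conditionally independent of the old values, given the old values in columns $<\xi$.

Rules can be composed, even $\omega$ many times. If we draw a parameter independently of the old values and apply a rule depending measurably on it, the result is again horizontal. In particular, horizontal extensions with a common domain are closed under convex combinations. Define the transitive relation
$$\nu\preceq\mu\iff \nu\le C\cdot\mu K\ \text{ for some rule $K$ and some }C<\infty .$$
If $\nu_1,\nu_2\preceq\mu$ have the same domain, then $\nu_1+\nu_2\preceq\mu$.

The *intensity* of $\mu$ in column $\xi$ is the weight-valued function
$$w^\mu_\xi(x)(t,k)=\mu\big(x(\xi,t)=k\ \big|\ x{\restriction}\xi\big),$$
taken to be $0$ when $(\xi,t)\notin\operatorname{dom}\mu$. The intensity *on* a set $S\subseteq I$ is obtained by replacing the entries with $(\xi,t)\notin S$ by $0$.

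A *padding* of a countable set $\{d_0,d_1,\dots\}\subseteq I$ is a product measure under which $x(d_n)$ is uniform on a finite set $\Omega_n$, where $\sum_n1/|\Omega_n|<\infty$. This sum is the *size* of the padding, and can be made arbitrarily small. In every standard tree, the intensities of a padding are tame and have norm at most its size.

### 3.2. Conditions

We define forcings $P_\zeta$ for $\zeta\le\omega_2$ by recursion, together with $P_\xi$-names $\dot T_\xi$ for standard trees. The names are arbitrary until §7. We shall prove that $P_\xi$ is proper using only the earlier names, so the recursion can always be continued.

A nonzero measure $\mu$ with domain contained in $\zeta\times\omega_1$ belongs to $P_\zeta$ if, for every $\xi<\zeta$,
$$\mu{\restriction}\xi\in P_\xi\quad\text{and}\quad \mu{\restriction}\xi\Vdash_{P_\xi} w^\mu_\xi(\dot x)\text{ is tame in }\dot T_\xi .$$
The order is $\preceq$, and $\dot x$ names the generic point of Lemma 3.1(b). Put $P=P_{\omega_2}$. Norms in column $\xi$ always refer to $\dot T_\xi$. Assertions that a measure forces something are vacuous if the measure is zero.

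An *initial set* is a subset of $I$ of the form $J=(\xi\times\omega_1)\cup(\{\xi\}\times S)$, with $S$ empty or co-countable. Its *length* is the least $\zeta$ with $J\subseteq\zeta\times\omega_1$. Let $P_J$ consist of the conditions with domain contained in $J$.

**Lemma 3.1.**

(a) *A nonzero measure dominated by a finite positive combination of conditions on the same domain is a condition. So is the product of a condition with a padding.*

(b) *A generic $G\subseteq P_J$ determines a point $x_G\in\omega^J$ such that, for $\mu\in G$ and ground-model Borel $E\subseteq\omega^{\operatorname{dom}\mu}$, we have $x_G\in E$ iff $\mu|E\in G$. Thus $\mu$ forces a Borel statement about $\dot x{\restriction}\operatorname{dom}\mu$ iff the statement holds $\mu$-almost everywhere.*

(c) *If $\nu\ll\mu$ are conditions with the same domain, then $\nu\Vdash\mu\in\dot G$.*

(d) *Let $J\subseteq J'$ be initial and $\mu\in P_{J'}$. Then $\mu{\restriction}J\in P_J$. Suppose $s\in P_J$ and $s=f\cdot(\mu{\restriction}J)K$ with $f$ bounded. Then $s^\frown\mu:=f\cdot\mu K$ is a condition below $\mu$ whose restriction to $J$ is $s$. Given the values in $J$, it has the same conditional law outside $J$ as $\mu$. In particular, restriction is a forcing projection from $P_{J'}$ to $P_J$.*

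*Proof.* We use simultaneous induction on the length.

(a) Suppose $\nu\le\sum_j\mu_j$. By induction $\nu{\restriction}\xi$ is a condition. Almost everywhere $w^\nu_\xi\le\sum_jf_jw^{\mu_j}_\xi$, where $f_j$ is the density of the absolutely continuous part of $\mu_j{\restriction}\xi$ with respect to $\nu{\restriction}\xi$. On $\{f_j>0\}$ we have $\nu{\restriction}\xi\ll\mu_j{\restriction}\xi$. By (b) and (c) for $P_\xi$, each summand is forced to be tame. The assertion about paddings is immediate.

(b) By padding, each point of $J$ lies in the domain of densely many conditions. For a countable Borel partition, the nonzero restrictions of $\mu$ to its pieces form a maximal antichain below $\mu$. This defines $x_G$ and proves the equivalence by induction on Borel codes.

(c) Partition the space into countably many sets on which $d\nu/d\mu$ is bounded.

(d) Restriction to $J$ only deletes entries of intensities, and it preserves $\preceq$. The rule $K$ reads only values in $J$, which gives the assertions about marginals and conditional laws. On $\operatorname{dom}\mu$, the intensity of $f\cdot\mu K$ is at most a finite multiple, depending on $x{\restriction}\xi$, of $w_\xi^\mu$. On the remaining points it is the intensity of $s$. Both are forced to be tame. ∎

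A condition $\mu$ *reads* a name $\dot r$ for a real if $\mu\Vdash\dot r=h(\dot x)$ for a ground-model Borel function $h$ on $\omega^{\operatorname{dom}\mu}$. The same term applies to countable objects coded by reals.

If $\dot r$ is a $P_J$-name, then $h$ may be taken to depend only on $x{\restriction}J$. Indeed, for each basic open set $U$, the $J$-marginals of $\mu|\{h\in U\}$ and $\mu|\{h\notin U\}$ are incompatible by (d), hence mutually singular by (a).

### 3.3. Costs

A *load* in column $\xi$ is a family $L=(L_{t,k})$ of measures, only countably many of them nonzero, all absolutely continuous with respect to one $\rho\in P_\xi$. Its density $dL/d\rho$ is a weight-valued function. Call $L$ *tame* if $\rho$ forces this weight to be tame. The *cost* of $L$ is
$$|L|=\inf\Big\{\int h\,d\rho:\ h\text{ Borel},\ \rho\Vdash\big\|\tfrac{dL}{d\rho}(\dot x)\big\|\le h(\dot x)\Big\}\in[0,\infty].$$
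The infimum is attained by an almost everywhere least $h$, which also serves for all restrictions of $\rho$. By Lemma 3.1, neither notion depends on $\rho$. Tameness is preserved by sums and domination. Cost is monotone, subadditive and positively homogeneous.

The load $L_\xi(\mu,S)$ has entries $(\mu|\{x(\xi,t)=k\}){\restriction}\xi$ for $(\xi,t)\in S\cap\operatorname{dom}\mu$, and zero entries elsewhere. Its density with respect to $\mu{\restriction}\xi$ is the intensity of $\mu$ on $S$. Passing to a horizontally extending condition does not increase the cost on the old points.

Let $p,p'$ be conditions of mass $1$, and $F$ a finite set of columns. We call $p'$ an *$(F,\varepsilon)$-extension* of $p$ if it is a horizontal extension and
$$|L_\xi(p',I\setminus\operatorname{dom}p)|\le\varepsilon\quad\text{for all }\xi\in F.$$

**Lemma 3.2 (Fusion).** *Suppose $p_{m+1}$ is an $(F_m,\varepsilon_m)$-extension of $p_m$, and $\sum_m\varepsilon_m<\infty$. Suppose the $F_m$ increase and eventually contain every column that is used. Then the projective limit is a condition, is horizontal over each $p_m$, and is an $(F_0,\sum_m\varepsilon_m)$-extension of $p_0$.*

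*Proof.* Argue by induction on the column $\xi$. The intensity of the limit is the sum of the intensity of $p_0$ and the intensities on the successive new domains. All of these are forced to be tame. For large $m$, the $m$-th new term has a forced norm bound $h_m$ with $\int h_m\le\varepsilon_m$. Hence $\sum h_m<\infty$ almost everywhere, and the series is forced to converge in $\mathcal W(\dot T_\xi)$. Summing the bounds also gives the cost estimate. ∎

### 3.4. Cutting off a rule

A horizontal extension of a condition need not be a condition. The following construction repairs it.

Let $p\in P_J$ have mass $1$. Let $\theta=p\Theta$ have domain $b\subseteq J$, and let $\nu=f\theta$ be a condition or zero, where $0\le f\le1$. For each column $\xi$ meeting $b$, choose a threshold $\eta_\xi>0$ and a point of $J\setminus b$ in that column, called its *marker*. Fix two paddings of the set consisting of $b\setminus\operatorname{dom}p$ and the markers. One uses only even colours and the other only odd colours. Let $h_\xi$ be the $\theta$-conditional expectation of $f$, given the columns $<\xi$ and the new values in column $\xi$.

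The *cut-off rule* $O$ acts as follows in column $\xi$.

- If all earlier markers are even, draw values by $\Theta_\xi$. If they give $h_\xi\ge\eta_\xi$, *keep* them and colour the marker by the even padding.
- In all other cases, colour all new points of the column by the odd padding.

Let $Z$ be the event that all markers are even. Let $\nu'$ be the product of $\nu$ with the even padding of the markers.

**Lemma 3.3.**

(a) *We have $(pO|Z){\restriction}b=\theta|\{\forall\xi\ h_\xi\ge\eta_\xi\}$, and $\nu\{\exists\xi\ h_\xi<\eta_\xi\}\le\sum_\xi\eta_\xi$.*

(b) *For $S\subseteq b\setminus\operatorname{dom}p$, the part of $L_\xi(pO,S)$ contributed by kept values is at most $\eta_\xi^{-1}L_\xi(\nu',S)$.*

(c) *The measure $pO$ is a condition.*

(d) *For every $q\preceq p$ in $P_J$ there are a horizontal extension $p'\in P_J$ of $p$ and a Borel set $E$ with $0\ne p'|E\preceq q$.*

*Proof.* The equality in (a) follows from the construction. Also $\nu\{h_\xi<\eta_\xi\}=\int_{\{h_\xi<\eta_\xi\}}h_\xi\,d\theta\le\eta_\xi$. Part (b) follows from $1_{\{h_\xi\ge\eta_\xi\}}\le h_\xi/\eta_\xi$.

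For (c), use induction on columns. The load on $\operatorname{dom}p$ is tame, the kept load is tame by (b), and the remaining intensity is dominated by the sum of the two padding intensities.

For (d), rescale so that $q\le p\Theta$. Apply the construction to $\nu=q$ with $\sum\eta_\xi<q(1)$, and take $E=Z\cap\{f\ge1/n\}$ for large $n$. ∎

## 4. Mixing and covering

An *experiment* over a condition $p$ of mass $1$ consists of columns $\zeta_0,\dots,\zeta_{l-1}$, called *sites*, and rules $K^\sigma$ ($\sigma\in2^l$) from $\operatorname{dom}p$ to a common domain. We regard $\sigma$ as a list of fair coins, and impose two requirements.

- The kernel $K^\sigma_\xi$ depends only on those $\sigma(j)$ with $\zeta_j=\xi$.
- The *mean* $q=2^{-l}\sum_\sigma q^\sigma$, where $q^\sigma=pK^\sigma$, is a condition.

Each coin can be tossed when its site is reached. Hence $q=pK$ for the mean rule $K_\xi=2^{-l}\sum_\sigma K^\sigma_\xi$. We denote the experiment by $(q^\sigma)$, with its base $p$, sites and rules understood. Sites may repeat, and $l=0$ is allowed.

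In the next two lemmas we work in $P_J$. The condition $p$ has mass $1$, the set $F$ consists of finitely many columns meeting $J$, and $\varepsilon>0$.

**Lemma 4.1 (Mixing).** *Let $p_i$ ($i\in\mathcal I$) list all $(F,\varepsilon)$-extensions of $p$. For each $i$ let $(q_i^\sigma)$ be an experiment over $p_i$, with mean $q_i$. Then for finitely many indices $i$ there are numbers $c_i>0$ with sum $1$, Borel sets $G_i$, and experiments $(o_i^\sigma)$ over $p$ with the following properties. The experiments have a common domain, $(o_i^\sigma)$ has the same sites as $(q_i^\sigma)$, and its mean $o_i$ satisfies:*

- **(M1)** *$\sum_ic_io_i$ is an $(F,2\varepsilon)$-extension of $p$;*
- **(M2)** *$\sum_ic_io_i(G_i)>1-\varepsilon$;*
- **(M3)** *$o_i|G_i\preceq q_i$, and $(o_i^\sigma|G_i){\restriction}\operatorname{dom}q_i\le q_i^\sigma$ for every $\sigma$;*
- **(M4)** *$o_i|G_i$ forces $\|(w_\xi^{o_i}-w_\xi^{q_i})^+\|\le\varepsilon$ for all $\xi\in F$.*

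No bound is assumed on the cost of $q_i$ over $p_i$.

Let $D$ be dense and open. A condition $r$ is *covered* by $D$ if, up to a null set, its space is a countable union of Borel sets $E$ with $r|E\in D$.

**Lemma 4.2 (Covering).** *For every dense open $D\subseteq P_J$, some $(F,\varepsilon)$-extension of $p$ is covered by $D$.*

Covering for $P_J$ has the following consequences.

- By fusion, one $(F,\varepsilon)$-extension can be covered by countably many given dense open sets.
- Such an extension can read countably many given names for reals, by deciding their digits. It can also bound names for countable ordinals.
- $P_J$ is proper. Given a countable elementary submodel $N$, perform a fusion of conditions in $N$ that covers all dense open sets in $N$. For each such $D$, the set $D\cap N$ is predense below the limit.

We prove both lemmas by induction on the length of $J$. Section 5 derives Mixing for $J$ from Covering for initial sets of smaller length. Here we supply the other half of the induction.

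*Proof of Covering from Mixing.* For $r$ of mass $1$, let $\operatorname{cv}(r)$ be the largest measure of a countable union of sets $E$ with $r|E\in D$. Let $\operatorname{cv}^*(r)$ be the supremum of $\operatorname{cv}(r')$ over horizontal extensions $r'\in P_J$. Under horizontal extension, $\operatorname{cv}$ increases and $\operatorname{cv}^*$ decreases.

Build a fusion $(r_m)$ from $p$, with $F\subseteq F_m$ and $\sum2\varepsilon_m\le\varepsilon$, treating each rational $c$ infinitely often. At a stage for $c$, take an $(F_m,\varepsilon_m)$-extension with $\operatorname{cv}^*\le c$ if there is one. Otherwise every such extension has a horizontal extension with $\operatorname{cv}>c$. Apply Mixing to these, with no coins, and let $r_{m+1}=\sum c_io_i$. By (M2) and (M3), $\operatorname{cv}(r_{m+1})\ge c-\varepsilon_m$.

For every rational $c$, the limit $r$ satisfies $\operatorname{cv}^*(r)\le c$ or $\operatorname{cv}(r)\ge c$. Hence $\operatorname{cv}(r)=\operatorname{cv}^*(r)$. Suppose this number is less than $1$. Restrict $r$ to the complement of a largest covered set, and extend the result into $D$. Lemma 3.3(d) gives a horizontal extension of $r$ with strictly larger $\operatorname{cv}$, a contradiction. ∎

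## 5. Proof of the mixing lemma

We first find a finite mixture that is correct up to a small loss. If none existed, duality would give a bounded submartingale that starts positive and ends at zero. We then repair the mixture by cutting off.

### 5.1. Plans

If $F=\emptyset$, any one $q_i$ works. So let $\xi^*=\max F$.

Divide column $\xi$ of $J$ into two *slots*. The slot $S_{2\xi}$ consists of the points outside $\operatorname{dom}p$, and $S_{2\xi+1}$ consists of the points in $\operatorname{dom}p$. The indices of slots are called *times*. Put
$$J_\tau=\bigcup_{\rho<\tau}S_\rho,\qquad Q_\tau=P_{J_\tau},\qquad\tau^*=2\xi^*+1 .$$
The times $2\xi$ with $\xi\in F$ are *protected*. By the induction hypothesis, Covering holds for $Q_\tau$ whenever $\tau<\tau^*$. Also put
$$\mathrm{tail}_i=\operatorname{dom}q_i\setminus\operatorname{dom}p_i,\qquad \mathrm{extra}_i=J\setminus\operatorname{dom}q_i .$$

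Let $\lambda_{i,\tau}$ be the conditional law under $q_i$ of its values in $S_\tau$, given its values in $J_\tau$. At odd times we use the Borel version given by $p$. At even times we use the version obtained by composing a rule from $p$ to $p_i$ with the mean rule of the experiment.

A measure whose domain contains $\operatorname{dom}q_i$ *follows $i$ from $\tau$* if, for every $\rho\ge\tau$, its values in $S_\rho\cap\operatorname{dom}q_i$ have conditional law $\lambda_{i,\rho}$ given all its values in $J_\rho$. Such measures need not be conditions. They can be constructed slot by slot, filling the extra points arbitrarily. The property is preserved by sums and by multiplication by functions of $x{\restriction}J_\tau$.

A *prior* is a finitely supported family $c=(c_i)_{i\in\mathcal I}$ of nonnegative rationals. Suppose $r\in Q_\tau$ and $r\preceq q_i{\restriction}J_\tau$ whenever $c_i>0$. A *plan* over $r$ at time $\tau$, with prior $c$, consists of measures $\theta_i,\nu_i$ (for $c_i>0$) on a common domain in $J$ such that:

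- $\theta_i{\restriction}J_\tau=r$, and $\theta_i$ follows $i$ from $\tau$;
- $\nu_i\le c_i\theta_i$, and $\nu_i$ is zero or a condition below $q_i$.

The *loss* of the plan is
$$\sum_i(c_i\theta_i-\nu_i)(1)+\sum_{\xi\in F,\ 2\xi\ge\tau}\Big(\Big|\sum_iL_\xi(\nu_i,\mathrm{tail}_i)\Big|+\sum_i\big|L_\xi(\nu_i,\mathrm{extra}_i)\big|\Big).$$
We say that $r$ *achieves* $(c,v)$ at time $\tau$ if there is such a plan whose restriction to each Borel $A\subseteq\omega^{\operatorname{dom}r}$ has loss at most $v\cdot r(A)$.

We may multiply $(c,v)$ by a positive rational, and we may delete indices without increasing $v$. Moreover, if $r$ achieves $(c,v)$, then so does every $s\preceq r$ in $Q_\tau$. To see this, write $s=f\cdot rK$ and use the measures $f\cdot\theta_iK$ and $f\cdot\nu_iK$. Lemma 3.1 shows that these form a plan. The conditional laws outside $J_\tau$ are unchanged, and forced norm bounds remain forced.

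**Proposition 5.1.** *For every $\eta\in(0,1)$, the trivial condition achieves at time $0$ some $(c,v)$ with $\sum_ic_i=1$ and $v<\eta$.*

Suppose this fails for $\eta$, and put $\kappa=\eta/(2|F|)$. For $\tau\le\tau^*$ we construct $Q_\tau$-names $\varphi_i^\tau$ for numbers in $[0,1]$ such that the following is forced:

$$\text{if some }r\in\dot G_\tau\text{ achieves }(c,v)\text{ at time }\tau,\text{ then }\sum_ic_i\varphi_i^\tau\le v.\tag{$*_\tau$}$$

Here $\dot G_\tau$ names the generic filter, and "achieves" is always the ground-model relation. By our supposition, we may start with $\varphi^0_i=\eta$.

### 5.2. Successor times

Let $\tau<\tau^*$ and work in $V[G_\tau]$. Put
$$z=x_{G_\tau},\qquad Y=\{i:q_i{\restriction}J_\tau\in G_\tau\},\qquad\lambda_i=\lambda_{i,\tau}(z)\quad(i\in Y).$$
If $\tau=2\xi$ is protected, let $\mathcal W=\mathcal W(T_\xi)$, and let $w_i\in\mathcal W$ be the intensity of $\lambda_i$ on $\mathrm{tail}_i$. Otherwise let $\mathcal W=\{0\}$, and interpret all weights in this subsection as $0$.

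A *ray* is a triple $(r,c,v)$ such that $r$ achieves $(c,v)$ at time $\tau+1$ and $r{\restriction}J_\tau\in G_\tau$. Let $m$ be the conditional law of the slot $S_\tau$ under $r$, evaluated at $z$. If $c_i>0$, then $m{\restriction}\operatorname{dom}q_i\ll\lambda_i$, because $r\preceq q_i{\restriction}J_{\tau+1}$. Associate with the ray
$$g_i=c_i\,\frac{d(m{\restriction}\operatorname{dom}q_i)}{d\lambda_i},\qquad e_i=c_i\cdot(\text{intensity of }m\text{ on }\mathrm{extra}_i)\in\mathcal W .$$
Both are $0$ if $c_i=0$.

**Claim 5.2.** *For every prior $c$ supported on $Y$ and finitely many rays $(r^n,c^n,v^n)$,*
$$\sum_ic_i\varphi_i^\tau\le\sum_nv^n+\sum_i\int\Big(c_i-\sum_ng_i^n\Big)^+d\lambda_i+\sum_i\Big\|\sum_ne_i^n\Big\|+\Big\|\sum_ic_iw_i\Big\| .$$

*Proof.* Let $v$ be a rational greater than the right side. The densities and weights in the formula are values at $z$ of ground-model Borel functions. Choose $s\in G_\tau$ below all $r^n{\restriction}J_\tau$ and all relevant $q_i{\restriction}J_\tau$, forcing rational upper bounds for the finitely many terms, with sum less than $v$. By $(*_\tau)$ it suffices to show in $V$ that $s$ achieves $(c,v)$.

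Replace $r^n$ by $s^\frown r^n$, and take witnessing plans $(\theta_i^n,\nu_i^n)$. Pad them outside $J_\tau$ to a common domain containing all relevant $\operatorname{dom}q_i$. This increases the costs by an arbitrarily small amount per unit mass. On this domain let $\theta_i^*$ follow $i$ from $\tau$ and have restriction $s$ to $J_\tau$.

For $c_i>0$ put $g_i=\sum_ng_i^n$ and $t_i=\min(1,c_i/g_i)$, and define
$$\nu_i=t_i\sum_n\nu_i^n,\qquad c_i\theta_i=t_i\sum_nc_i^n\theta_i^n+(c_i-g_i)^+\theta_i^* .$$
Since $t_ig_i+(c_i-g_i)^+=c_i$, the measure $\theta_i$ restricts to $s$ and has the prescribed conditional law at time $\tau$. It also has the prescribed laws at later times. Thus this is a plan over $s$.

We estimate its loss per unit of $s$-measure. The missing mass inherited from the rays and the costs at later times contribute at most $\sum_nv^n$. The additional missing mass is $\sum_i\int(c_i-g_i)^+d\lambda_i$. If $\tau$ is protected, then the tail load at time $\tau$ has density at most $\sum_ic_iw_i$, and the extra load of $\nu_i$ has density at most $\sum_ne_i^n$. All these estimates hold up to the padding error. For small enough paddings, $s$ achieves $(c,v)$. ∎

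We use the Mazur–Orlicz form of the Hahn–Banach theorem [10]. Let $\Phi$ be sublinear on a real vector space, and let $(u_j,t_j)$ be a family of pairs of a vector and a real. If $\sum\beta_jt_j\le\Phi(\sum\beta_ju_j)$ for all finite nonnegative combinations, then some linear $\ell\le\Phi$ has $\ell(u_j)\ge t_j$ for all $j$.

Apply this to the algebraic direct sum $\bigoplus_{i\in Y}L^1(\lambda_i)\oplus\bigoplus_{i\in Y}\mathcal W\oplus\mathcal W$, with
$$\Phi(g,e,w)=\sum_i\int g_i^+d\lambda_i+\sum_i\|e_i\|+\|w\| .$$
For $i\in Y$ use the pair $((\mathbf 1_i,0,w_i),\varphi_i^\tau)$, where $\mathbf 1_i$ is the constant $1$ in the $i$-th summand. For each ray use the pair $((-g,e,0),-v)$. Claim 5.2 gives the hypothesis for rational coefficients, and continuity gives it for all coefficients.

We obtain Borel functions $\psi_i$ with values in $[0,1]$, and functionals $\Lambda_i,\Lambda$ on $\mathcal W$ of norm at most $1$, such that
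$$\int\psi_i\,d\lambda_i+\Lambda(w_i)\ge\varphi_i^\tau\qquad(i\in Y),\tag{5.1}$$
$$\sum_i\Big(\int\psi_ig_i\,d\lambda_i-\Lambda_i(e_i)\Big)\le v\qquad\text{for every ray }(r,c,v).\tag{5.2}$$
Take each $\psi_i$ to be the limsup of a sequence of rational cylinder step functions, so that it is coded by a real. Covering for $Q_\tau$ then gives $\psi_i=\Psi_i(z,\cdot)$ for a ground-model Borel function $\Psi_i$.

For $i\notin Y$ set $\varphi_i^{\tau+1}=0$. For $i\in Y$ there are two cases.

*If $\tau$ is unprotected,* set $\varphi_i^{\tau+1}=\psi_i(\dot x)$. When $S_\tau$ misses $\operatorname{dom}q_i$, the function $\psi_i$ is a constant $\ge\varphi_i^\tau$. In that case first lower it to $\varphi_i^\tau$, which preserves (5.1) and (5.2).

*If $\tau$ is protected,* use Lemma 2.1 to choose levels $\gamma^\tau$ and $\gamma_i$ from which $\Lambda$ and $\Lambda_i$, respectively, vanish. Let $D_i=\{d_0,d_1,\dots\}$ be the set of points of $S_\tau\cap\mathrm{extra}_i$ of level below $\gamma_i$.

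Write $\delta_{d,k}$ for the unit weight at point $d$ and colour $k$. Every finite sum $\sum_k\pm\delta_{d,k}$ has norm at most $1$, so $\Lambda_i(\delta_{d,k})\to0$ as $k\to\infty$. Hence there is a padding $\pi_i$ of $D_i$ that uses at $d_n$ only colours $k$ with $|\Lambda_i(\delta_{d_n,k})|\le\kappa2^{-n-1}$. If a probability measure is dominated by a multiple of $\pi_i$, then its intensity $e$ is the norm-convergent sum of its parts at the points $d_n$. Therefore
$$|\Lambda_i(e)|\le\kappa.\tag{5.3}$$

In $V[G_{\tau+1}]$, call $i$ *shielded* if some $r\in G_{\tau+1}$ has domain containing $D_i$, and its conditional law on $D_i$, evaluated at $z$, is dominated by a multiple of $\pi_i$. Every stronger member of $G_{\tau+1}$ is then also a witness. Set $\varphi_i^{\tau+1}=(\psi_i(\dot x)-\kappa)^+$ if $i$ is shielded, and $\varphi_i^{\tau+1}=0$ otherwise.

To verify $(*_{\tau+1})$, put $\kappa'=\kappa$ if $\tau$ is protected and $\kappa'=0$ otherwise. Suppose $r\in G_{\tau+1}$ achieves $(c,v)$ but $\sum c_i\varphi_i^{\tau+1}>v$. Delete the indices with $\varphi_i^{\tau+1}=0$. Strengthen $r$ within $G_{\tau+1}$ so that it is concentrated on the Borel set
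$$\Big\{\sum_ic_i(\Psi_i-\kappa')>v\Big\},$$
and, in the protected case, witnesses that all remaining indices are shielded. Then $(r,c,v)$ is a ray with $\sum_i\int\psi_ig_i\,d\lambda_i>v+\kappa'\sum_ic_i$. By (5.3) and the choice of $\gamma_i$, we have $|\Lambda_i(e_i)|\le\kappa'c_i$. This contradicts (5.2).

### 5.3. Limit times

At a limit $\tau$ put $\varphi_i^\tau=\liminf_{\rho\to\tau}\varphi_i^\rho$. Suppose $r$ achieves $(c,v)$ at time $\tau$, by a plan $(\theta_i,\nu_i)$.

For $c_i>0$ write $r=f_i\vartheta_i$, where $\vartheta_i$ is a horizontal extension of $q_i{\restriction}J_\tau$ and $f_i$ is bounded. Extend $\vartheta_i$ to a measure $\vartheta_i^*$ on the domain of the plan that follows $i$ from $0$. For $\rho<\tau$ above all protected times less than $\tau$, put
$$f_i^\rho=\mathbb E_{\vartheta_i}(f_i\mid x{\restriction}J_\rho),\qquad t_i=\min(1,f_i^\rho/f_i),$$
$$\nu_i'=t_i\nu_i,\qquad\theta_i'=t_i\theta_i+(f_i^\rho-f_i)^+\vartheta_i^* ,$$
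with $t_i=1$ where $f_i=0$. The $J_\tau$-marginal of $\theta_i'$ is $f_i^\rho\vartheta_i$. So $(\theta_i',\nu_i')$ is a plan over $r{\restriction}J_\rho$ at time $\rho$. Its loss on a set $A$ is at most
$$v\cdot r(A)+\sum_ic_i\int_A(f_i^\rho-f_i)^+d\vartheta_i .$$
Let $\Delta_\rho$ be the density of the second term with respect to $r{\restriction}J_\rho$. By martingale convergence, $\int\Delta_\rho\,dr\to0$ as $\rho\to\tau$. Thus above any $\rho_0<\tau$ there are countably many $\rho$ for which the infimum of the $\Delta_\rho$ is $0$ almost everywhere.

Now suppose $r\in G_\tau$ and $v'>v$ is rational. By Lemma 3.1(b), for cofinally many $\rho$ the condition $(r{\restriction}J_\rho)|\{\Delta_\rho<v'-v\}$ belongs to $G_\rho$. It achieves $(c,v')$, so $\sum c_i\varphi_i^\rho\le v'$. Taking lower limits proves $(*_\tau)$.

### 5.4. The contradiction

Apply Covering in $P_{\xi^*}$ to $p{\restriction}\xi^*$, with tolerance $\varepsilon/2$, to bound the finitely many names $\gamma^\tau$ by one $\gamma<\omega_1$. Apply the resulting rule to $p$, and then pad. We obtain an $(F,\varepsilon)$-extension $p_i$ of $p$ that forces these bounds and whose domain contains all points of $J$ of level below $\gamma$ in the columns of $F$.

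Fix this $i$. In those columns its tail lies at levels $\ge\gamma$, so the term $\Lambda(w_i)$ in (5.1) vanishes. Thus for every $\tau<\tau^*$,
$$q_i{\restriction}J_\tau\Vdash\int\psi_i^\tau\,d\lambda_{i,\tau}\ge\varphi_i^\tau,\tag{5.4}$$
where $\psi_i^\tau$ is the function chosen at time $\tau$.

Say that $b>0$ is *attained at $\tau$* if some $r\preceq q_i{\restriction}J_\tau$ in $Q_\tau$ forces $\varphi_i^\tau\ge b$. The number $\eta$ is attained at $0$.

*Suppose $b$ is attained at $\rho$, and $\tau$ is the first protected time $\ge\rho$. Then $b$ is attained at $\tau$.* Let $r$ be a witness of mass $1$. Choose a countable closed set $\Sigma\subseteq[\rho,\tau]$ containing the endpoints, each time in $[\rho,\tau)$ whose slot meets $\operatorname{dom}q_i$, and the successors of those times. At the other steps $\varphi_i$ does not change.

By Covering, $r^\frown(q_i{\restriction}J_\tau)$ has a horizontal extension $r'\in Q_\tau$ that reads the names $\varphi_i$ at times in $\Sigma$ and the names $\psi_i$ at times in $\Sigma\cap\tau$. From time $\rho$ onward, $r'$ still has the conditional laws $\lambda_{i,\cdot}$ on $\operatorname{dom}q_i$. By (5.4), the readings of $\varphi_i$ satisfy the submartingale inequality at successor steps of $\Sigma$. By induction they satisfy it at limits too, since a bounded submartingale on a countable index set has left limits almost surely. Hence the reading of $\varphi_i^\tau$ has mean at least $b$. Restrict $r'$ to the positive-measure set on which it is at least $b$.

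*Suppose $b>\kappa$ is attained at a protected time $\tau$. Then $b-\kappa$ is attained at $\tau+1$.* Strengthen the witness to decide $\gamma_i$ and to read $\psi_i^\tau$ and $\pi_i$. Extend it by $\lambda_{i,\tau}$ and, independently, by $\pi_i$. The result is a condition below $q_i{\restriction}J_{\tau+1}$ forcing that $i$ is shielded. By (5.4), the set $\{\psi_i^\tau\ge b\}$ has positive measure. Restrict to it.

It follows that $\eta-|F|\kappa=\eta/2$ is attained at $\tau^*$, say by $r$. No protected times remain. So $\theta_i=\nu_i=r^\frown q_i$ is a plan of loss $0$, with prior $1$ at $i$. By $(*_{\tau^*})$, $r$ forces $\varphi_i^{\tau^*}=0$. This contradiction proves Proposition 5.1. ∎

### 5.5. From a plan to experiments

Let $\beta>0$ be small. Take a plan $(\theta_i,\nu_i)$ at time $0$ with $\sum c_i=1$ and loss less than $\beta^2$. Put $f_i=d\nu_i/d(c_i\theta_i)$.

Since $\theta_i$ follows $i$ from $0$, it is a horizontal extension $p\Theta_i$. In column $\xi$, the rule $\Theta_i$ draws the new values in $\operatorname{dom}q_i$ by $\lambda_{i,2\xi}$, and then draws the extra values by a conditional law. In the first draw, replace the mean rule of the $i$-th experiment by its $\sigma$-th rule. This gives rules $\Theta_i^\sigma$ with mean $\Theta_i$, and $(p\Theta_i^\sigma){\restriction}\operatorname{dom}q_i=q_i^\sigma$.

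Cut off $\Theta_i$ using $f_i$. Use threshold $\beta$ in the columns of $F$, other thresholds with sum at most $\beta$, paddings of size at most $\beta$, and the same markers for all $i$. Apply the same procedure, with the same functions $h_\xi$, to each $\Theta_i^\sigma$. By Lemma 3.3 this gives experiments $(o_i^\sigma)$ over $p$, with the required sites.

Fix $\xi\in F$. The new load of $\sum c_io_i$ has three parts.

- The kept tail and extra values cost at most $\beta^{-1}\beta^2=\beta$, by Lemma 3.3(b).
- The paddings cost at most $2\beta$.
- The kept values on the sets $\operatorname{dom}p_i\setminus\operatorname{dom}p$ cost at most $\varepsilon$.

For the last item, restrict $o_i{\restriction}\xi$ to the event that values are kept in column $\xi$ with positive conditional probability. By Lemma 3.3(b) and Lemma 3.1(c), this measure forces $p_i{\restriction}\xi$ into the generic filter. Its marginal on $\operatorname{dom}(p_i{\restriction}\xi)$ is at most $p_i{\restriction}\xi$. So the forced bound witnessing that $p_i$ is an $(F,\varepsilon)$-extension applies, and has integral at most $\varepsilon$. Thus (M1) holds if $3\beta\le\varepsilon$.

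Let $u_{i,\xi}$ be the least forced bound for the norm of the intensity of $o_i$ contributed by kept extra values and paddings. Then $\sum_ic_i\int u_{i,\xi}\,do_i\le3\beta$. The rest of the intensity of $o_i$ is at most that of $q_i$.

Let $G_i$ be the event that all markers are even, $f_i\ge1/2$, and $u_{i,\xi}\le\varepsilon$ for all $\xi\in F$. On $G_i$, the measure $o_i$ is at most $2/c_i$ times the product of $\nu_i$ with the even marker padding. Properties (M3) and (M4) follow. Finally, Lemma 3.3(a) and Markov's inequality give
$$1-\sum_ic_io_i(G_i)\le2\beta^2+2(|F|+1)\beta+3|F|\beta/\varepsilon .$$
For small $\beta$ this proves (M2). Mixing and Covering now hold for all initial sets. ∎

## 6. Forcing a ladder into an uncountable set

Fix a large regular $\chi$. Call $(N,\in,\langle\dot T_\xi\rangle_{\xi<\omega_2},p_0,\dot X)$ *relevant* if $N\prec H(\chi)$ is countable and contains the three parameters, and $p_0\in P$ has mass $1$ and forces that $\dot X$ is an uncountable subset of $\omega_1$. Put $\delta=N\cap\omega_1$ and $a=N\cap I$.

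A *certificate* for this structure consists of an increasing sequence $(\alpha_n)$ cofinal in $\delta$, conditions $r_n\in N$, and a nonzero measure $\nu$ on $\omega^a$, such that:

- **(C1)** $\nu\preceq r_n\preceq p_0$ and $r_n\Vdash\alpha_n\in\dot X$ for all $n$;
- **(C2)** for all $\xi\in N\cap\omega_2$ and $\beta<\delta$, some $r_n{\restriction}\xi$ reads $\dot T_\xi{\restriction}\beta$ by a Borel function in $N$;
- **(C3)** for each $\xi\in N\cap\omega_2$ and $\nu$-almost every $x$, the weight $w_\xi^\nu(x)$ is tame in the tree on $\delta$ given by these readings.

The set $\{\alpha_n\}$ is the *ladder* of the certificate.

**Lemma 6.1.** *The measure $\nu$ of a certificate is a condition forcing its ladder into $\dot X$. If a relevant structure has a certificate, then every isomorphic relevant structure has a certificate with the same ladder.*

*Proof.* Suppose inductively that $\nu{\restriction}\xi$ is a condition, where $\xi\in N$. It is below every $r_n{\restriction}\xi$, so it forces that the tree in (C3) is $\dot T_\xi{\restriction}\delta$. By (C3) and Lemma 3.1(b), it forces $w_\xi^\nu$ to be tame. Columns outside $N$ have zero intensity. Hence $\nu\in P$, and (C1) gives the first assertion.

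An isomorphism of relevant structures fixes their countable ordinals and induces an order isomorphism of their columns. Measures and Borel functions in $N$ have countable codes, so the isomorphism acts on them by renaming columns. The properties of the individual $r_n$ transfer by elementarity. Rename the columns of $\nu$ in the same way. The relations $\nu\preceq r_n$ and property (C3) are invariant under this renaming. ∎

**Proposition 6.2.** *Every relevant structure has a certificate.*

*Proof.* We take one condition forcing an ordinal above $\delta$ into $\dot X$, and insert infinitely many reflections of it below $\delta$. The reflections share coins, so that they succeed simultaneously with positive probability.

**Step 1: a fusion over $N$.** Choose increasing finite sets $F_m$ with union $N\cap\omega_2$. Construct $p_m\in N$ so that $p_{m+1}$ is an $(F_m,2^{1-m})$-extension of $p_m$. Arrange that each dense open set in $N$ covers some $p_m$.

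Also treat each set $\mathcal S\in N$ of experiments at infinitely many stages $m$, as follows.

- If some $(F_m,2^{-m})$-extension of $p_m$ is the base of no experiment in $\mathcal S$, let $p_{m+1}$ be such an extension.
- Otherwise choose an experiment in $\mathcal S$ over each such extension, apply Mixing, and let $p_{m+1}=\sum_ic_io_i$.

By elementarity, all choices at each stage can be made in $N$. The limit $p$ is a condition with domain $a$. For $\xi\in N$ and $\beta<\delta$, some $p_m$ reads $\dot T_\xi{\restriction}\beta$.

Call $\operatorname{dom}p_{m+1}\setminus\operatorname{dom}p_m$ *block $m$*. Let $v_{m,\xi}$ be the intensity of $p_{m+1}$ on that block in column $\xi$.

**Step 2: one experiment above $\delta$.** Some extension of $p$ forces an ordinal $\alpha\ge\delta$ into $\dot X$. By Lemma 3.3(d), there are a horizontal extension $q\in P$ of $p$ and a Borel set $B$ with
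$$q(B)>0,\qquad q|B\Vdash\alpha\in\dot X .$$
By a further fusion over a larger countable model, we may assume that $q$ reads each $\dot T_\xi$, for $\xi\in N$, on all levels used by $q$, including level $\delta$. Norms will now be computed in these read trees. Any norm inequality forced by a restriction of $q$ holds almost everywhere on that restriction. Let $w_\xi$ be the intensity of $q$ outside $a$. For $\xi\in N$ it is supported on levels $\ge\delta$.

For each column $\zeta$ of $q$ take an infinite sequence $y_\zeta$ of independent fair coins. Realize the rule from $p$ to $q$ by Borel maps that compute the new values in column $\zeta$ from $y_\zeta$ and the values in earlier columns. Let $\mu_0$ be the product of $p$ with the law of $y=(y_\zeta)_\zeta$. Under $\mu_0$, the resulting colouring $z(x,y)$ has law $q$.

Take any finite list $s$ of these coins, and any $m$. Running the fusion from $p_m$ to $p$, and then the rule to $q$ with the values of $s$ prescribed, gives an experiment over $p_m$ with mean $q$. Its sites are the columns of the coins. Call it the *original experiment* for $s$ over $p_m$.

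**Step 3: the recursive construction.** List as *tasks* $j=1,2,\dots$ all $\xi\in N\cap\omega_2$, and all triples $(\xi,\gamma,b)$ with $\xi\in N\cap\omega_2$, $\gamma<\delta$ and $b$ a positive rational. Let $\xi_j$ be the column of task $j$. Each task receives a region $R_j$ and a rational bound $b_j$.

- For a task $\xi$, the region is $\omega_1\times\omega$, and we choose $b_j$.
- For a task $(\xi,\gamma,b)$, the bound is $b$, and we choose $R_j$ of the form $R(\gamma,k)$.

Put $m_0=-1$ and $c_*=q(B)/2$. At step $n\ge1$ we choose $R_n$ and $b_n$, a stage $m_n>m_{n-1}$, and one of the experiments mixed at that stage, denoted $(\hat o_n^\sigma)$. We identify its coins with a finite list $s_n$ of coins from $y$, subject to the following requirement.

> **(S)** A coin of $s_n$ from a column $\zeta\in N$ has site $\zeta$. A coin from a column outside $N$ has a site outside $\{\xi_1,\dots,\xi_n\}$.

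We also choose a Borel set $Z_n\in N$ and an ordinal $\alpha_n<\delta$ with $\hat o_n|Z_n\Vdash\alpha_n\in\dot X$.

Define $\mu_n$ as follows. Draw $y$, draw the initial values by $p_0$, and draw the blocks successively by the rules of the fusion. The exception is that block $m_j$, for $1\le j\le n$, is drawn by the rule of $\hat o_j^\sigma$, where $\sigma$ lists the values of the coins $s_j$. A mixed experiment with $l$ coins satisfies $o_i^\sigma\le2^lc_i^{-1}p_{m+1}$. Hence $\mu_n$ has bounded density with respect to $\mu_0$.

Let $v^n_{m,\xi}=v_{m,\xi}$, except that on block $m_j$, for $1\le j\le n$, we use the intensity of the mean $\hat o_j$. For $1\le j\le n+1$ put
$$U_j^n=\sum_{m>m_{j-1}}v^n_{m,\xi_j}+w_{\xi_j}.$$
Let $E_n$ be the event that $z\in B$ and that, for all $1\le j\le n$,
$$x\in Z_j\quad\text{and}\quad\|U_j^n1_{R_j}\|<b_j .$$
We maintain
$$\mu_n(E_n)>c_* .\tag{6.1}$$
This holds for $n=0$. Suppose it holds for $n$, and let $F=\{\xi_1,\dots,\xi_{n+1}\}$.

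*Describing the original experiment inside $N$.* The weight $U^n_{n+1}$ is dominated by the intensity of $q$, so it is tame almost everywhere. We can therefore choose $R_{n+1}$ and $b_{n+1}$, then a rational $\varepsilon>0$, and then $M<\omega$, so that the event
$$E=E_n\cap\bigcap_{j\le n+1}\{\|U_j^n1_{R_j}\|\le b_j-4\varepsilon\}\cap\bigcap_{\xi\in F}\{\|w_\xi1_{R(\delta,M)}\|<\varepsilon\}$$
has $\mu_n(E)>c_*+7\varepsilon$.

Let $D$ be an integer bounding $d\mu_n/d\mu_0$. Choose a finite union of cylinders $C$ with $\mu_0(C\mathbin\triangle E)<\varepsilon/D$. It depends on a finite list $s_{n+1}$ of coins, say $l$ of them, and on finitely many values of $x$. Choose $\bar m>m_n$ so that these values lie in $\operatorname{dom}p_{\bar m}$. As a subset of $\omega^{\operatorname{dom}p_{\bar m}}\times2^l$, the set $C$ belongs to $N$. So do the functions
$$W_j=\sum_{m_{j-1}<m<\bar m}v^n_{m,\xi_j}.$$
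Fix any $\beta<\delta$ above the earlier $\alpha_j$.

Let $\mathcal S$ consist of the experiments $(r^\sigma)_{\sigma\in2^l}$ whose base is a horizontal extension of $p_{\bar m}$, whose sites satisfy (S) for $s_{n+1}$, and for which there are an ordinal $\alpha'>\beta$ and a Borel set $Z$ with the following properties. Here $r$ is the mean, and $\bar w_j$ is its intensity in column $\xi_j$ outside $\operatorname{dom}p_{\bar m}$.

1. The condition $r|Z$ forces that $\alpha'\in\dot X$ and that $\|(W_j+\bar w_j)1_{R_j}\|\le b_j-4\varepsilon$ for all $j\le n+1$.
2. $2^{-l}\sum_\sigma r^\sigma\{x:(x,\sigma)\in C,\ x\notin Z\}<\varepsilon/D$.

All parameters of this definition lie in $N$. In particular, (S) specifies only finitely many sites in $N$ and asks the others to avoid $F$. Hence $\mathcal S\in N$.

For every $m\ge\bar m$, the original experiment for $s_{n+1}$ over $p_m$ belongs to $\mathcal S$. Indeed, $E$ depends only on the colouring $z$, and we may take $\alpha'=\alpha$ and $Z=E$. Since this also applies to $p_{m+1}$, the second alternative of Step 1 was used at every stage $m\ge\bar m$ for $\mathcal S$.

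*Choosing a reflection.* Take a large such stage $m$, with $F\subseteq F_m$. Let $c_i,(o_i^\sigma),G_i$ be the objects supplied by Mixing. Let $\alpha^i,Z^i\in N$ witness that the corresponding input experiments belong to $\mathcal S$.

Choose $i$ at random with probabilities $c_i$. Modify $\mu_n$ by drawing block $m$ with the rule of $o_i^\sigma$, where $\sigma$ lists the values of $s_{n+1}$. Let $\bar\mu$ be the joint law of $(i,x,y)$. Let $u_\xi$ be the intensity of $o_i$ on block $m$. The construction gives three comparisons.

- (A) The $(x,y)$-marginal of $\bar\mu$ is at most $2^l\mu_n$, and agrees with $\mu_n$ on $(x{\restriction}\operatorname{dom}p_m,y)$.
- (B) The joint law of $(i,\sigma,x{\restriction}\operatorname{dom}p_{m+1})$ is at most $D$ times the law given by $c_i2^{-l}o_i^\sigma$.
- (C) We have $\bar\mu\le2^lD\mu^\circ$. Under $\mu^\circ$, the index $i$ has law $c$, block $m$ is drawn by $o_i$, all other values of $x$ are drawn by the fusion, and $y$ is independent. The $(x,y)$-marginal of $\mu^\circ$ is $\mu_0$.

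Every fixed event can be approximated in $\mu_n$-measure by events depending on $y$ and finitely many blocks. So (A) gives $\bar\mu(E\cap C)>c_*+5\varepsilon$ for large $m$. For large $m$, each of the following statements fails with $\bar\mu$-probability less than $\varepsilon$.

**(i)** $x\in G_i$. The failure probability is at most $D2^{-m}$, by (B) and (M2).

**(ii)** If $(x,\sigma)\in C$ and $x\in G_i$, then $x\in Z^i$. This follows from (B), (M3) and property 2.

**(iii)** $\sum_{m'>m}\|v_{m',\xi}\|<\varepsilon$ for all $\xi\in F$. This follows from (C) and the cost bounds of the fusion.

**(iv)** $u_\xi[t,k]<\varepsilon$ whenever $\xi\in F$, $k<M$, and $t$ is one of the first $M$ nodes of level $\delta$.

To prove (iv), note that the predecessor set of $t$ is a function of $(x{\restriction}\xi,y)$. Under $\mu^\circ$, the conditional expectation of $u_\xi$ given these variables is $v_{m,\xi}$. Hence $\mathbb E_{\mu^\circ}u_\xi[t,k]\le2^{1-m}$. By (C), the failure probability is at most $|F|M^22^lD2^{1-m}/\varepsilon$.

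Thus $E$, $C$ and (i)–(iv) hold together with probability greater than $c_*$. Work on this event, ignoring null sets, and assume $2^{-m}<\varepsilon$. Fix $j\le n+1$, and write $\xi=\xi_j$ and $A=W_j+\sum_{\bar m\le m'<m}v_{m',\xi}$. The definition of $E$ gives
$$\|(A+w_\xi)1_{R_j}\|\le b_j-4\varepsilon .$$
Since $x\in G_i\cap Z^i$, property 1, (M3) and (M4) give
$$\|(A+u_\xi)1_{R_j}\|\le b_j-3\varepsilon .$$
For every node $t$ and colour $k$, either $u_\xi[t,k]<\varepsilon$ or $w_\xi[t,k]<\varepsilon$. The first holds by (iv) if $k<M$ and $t$ lies in the cone above one of the first $M$ nodes of level $\delta$. Otherwise the second holds by the definition of $E$. Consequently
$$\|(A+u_\xi+w_\xi)1_{R_j}\|\le b_j-2\varepsilon .$$
By (iii), adding the blocks after $m$ leaves the norm below $b_j$.

Choose $i$ for which the conditional probability of this event exceeds $c_*$. Set
$$m_{n+1}=m,\qquad(\hat o_{n+1}^\sigma)=(o_i^\sigma),\qquad Z_{n+1}=G_i\cap Z^i,\qquad\alpha_{n+1}=\alpha^i .$$
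Then (6.1) holds for $n+1$. Since $\beta<\delta$ was arbitrary, we can make $(\alpha_n)$ increasing and cofinal in $\delta$.

**Step 4: the limit.** Let $\mu_\infty$ use all the selected experiments. It agrees with $\mu_n$ on $y$ and the values before block $m_{n+1}$. Let $\mu$ be its $x$-marginal, and let $v^\infty_{m,\xi}$ be the eventual value of $v^n_{m,\xi}$. Put $V_j=\sum_{m>m_{j-1}}v^\infty_{m,\xi_j}$ and
$$E_\infty=\bigcap_{j\ge1}\big(Z_j\cap\{\|V_j1_{R_j}\|\le b_j\}\big).$$
The norm inequalities can be checked on finite partial sums, and each bounded part of each tree is read at a finite stage. So $E_\infty$ is a countable intersection of events depending on finitely many blocks. Each of these events contains $E_n$, up to a $\mu_n$-null set, for all large $n$. By (6.1), $\mu(E_\infty)\ge c_*$.

Put $\nu=\mu|E_\infty$ and $r_n=\hat o_n|Z_n$. We check that these form a certificate.

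Under $\mu_\infty$, the law of $(x{\restriction}\operatorname{dom}\hat o_n,y)$ is dominated by a multiple of the product of $\hat o_n$ with the law of $y$. For fixed $y$, the later blocks are drawn by a rule. By §3.1, $\mu\preceq\hat o_n$, and hence $\nu\preceq r_n$. This gives (C1). Property (C2) holds because $r_n\preceq p_{m_n}$.

For (C3), fix a task $j$ and put $\xi=\xi_j$. Since $\nu\preceq p_{m_{j-1}+1}$, the intensity of $\nu$ on $\operatorname{dom}p_{m_{j-1}+1}$ is almost everywhere dominated by a finite multiple of a tame weight.

Consider the later blocks. By (S), the coins $y_\xi$ are used only in column $\xi$, so they are independent of $x{\restriction}\xi$ under $\mu_\infty$. Again by (S), for $n\ge j$ the kernel of $\hat o_n^\sigma$ in column $\xi$ uses no other coins. The intensity of $\mu$ on the later blocks is therefore exactly $V_j$. That of $\nu$ is at most $V_j/h$, where
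$$h=\mu(E_\infty\mid x{\restriction}\xi).$$
The function $h$ is positive $\nu$-almost everywhere, and it is the same for all tasks in column $\xi$.

The task $\xi$ now shows that $\|w_\xi^\nu\|<\infty$ almost everywhere. The task $(\xi,\gamma,b)$ shows that
$$\limsup_{k\to\infty}\|w_\xi^\nu1_{R(\gamma,k)}\|\le b/h$$
almost everywhere. Letting $b\to0$ for each $\gamma<\delta$ proves (C3). ∎

## 7. Proof of the theorem

Assume $\diamondsuit$ and $2^{\aleph_1}=\aleph_2$.

**Preservation.** The forcing $P$ is proper by §4. Densely many conditions read any given name for an element of $\omega^\omega$. A Borel function into $\omega^\omega$ is bounded by one sequence on a set of positive measure. Hence $P$ is $\omega^\omega$-bounding.

By CH, $|P_\xi|\le\aleph_1$ for $\xi<\omega_2$. Given conditions $\mu_\xi$ ($\xi<\omega_2$), apply Fodor's lemma on the ordinals of cofinality $\omega_1$. We obtain $\xi<\zeta$ with $\mu_\xi{\restriction}\xi=\mu_\zeta{\restriction}\zeta$ and $\mu_\xi\in P_\zeta$. Every measure is a horizontal extension of its restriction to an initial segment of columns. So $\mu_\xi\preceq\mu_\zeta{\restriction}\zeta$, and $\mu_\xi{}^\frown\mu_\zeta$ extends both conditions. Thus $P$ has the $\aleph_2$-c.c.

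**All Aronszajn trees are special.** Every standard tree in the final extension has a nice $P_\xi$-name for some $\xi<\omega_2$. It is a standard tree in every later intermediate extension. There are $\aleph_2$ such names. By the usual bookkeeping, we can choose the $\dot T_\xi$ so that every standard tree of the final extension is some $T_\xi$. Wherever a scheduled name fails to denote a standard tree, it is replaced by a name that does.

Let $f(t)=x_G(\xi,t)$. Fix a node $t$ and a colour $k$. Densely many conditions $\mu$ read $\dot T_\xi$ through the level of $t$ and have all points of column $\xi$ through that level in their domain. Under such a $\mu$, the conditional expected number of nodes $s\le t$ of colour $k$ is $w_\xi^\mu[t,k]$, which is finite almost everywhere. So $\mu$ forces that there are only finitely many such nodes. It follows that
$$t\longmapsto\big(f(t),\ |\{s<_{T_\xi}t:f(s)=f(t)\}|\big)$$
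maps $T_\xi$ into $\omega\times\omega$ and is injective on chains. Hence $T_\xi$ is special.

**The club principle.** In the ground model, fix a $\diamondsuit$-sequence guessing structures on $\omega_1$ with one binary relation and three constants. Suppose its guess at $\delta$ is isomorphic to a relevant structure with $N\cap\omega_1=\delta$. Choose such a structure and, by Proposition 6.2, a certificate for it. Let $A_\delta$ be its ladder. For all other limit $\delta$, let $A_\delta$ be any cofinal subset of order type $\omega$.

Suppose $p_0$ forces that $\dot X\subseteq\omega_1$ is uncountable. We may assume that $p_0$ has mass $1$. Take an elementary submodel of $H(\chi)$ of size $\aleph_1$ that includes $\omega_1$ and contains $\langle\dot T_\xi\rangle_{\xi<\omega_2}$, $p_0$ and $\dot X$. Copy it, with these three constants, onto $\omega_1$.

For club many $\delta$, the restriction of the copy to $\delta$ corresponds to a relevant structure with these parameters and with $N\cap\omega_1=\delta$. The $\diamondsuit$-sequence guesses one of these restrictions. By Lemma 6.1, that structure has a certificate with ladder $A_\delta$. Its measure is a condition below $p_0$ forcing $A_\delta\subseteq\dot X$.

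Therefore $\langle A_\delta\rangle$ is a ♣-sequence in the extension. The hypotheses of the theorem hold in $L$, so the consistency of ZFC suffices for the consistency of ♣ together with "every Aronszajn tree is special". ∎
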